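\documentclass[a4paper]{amsart}
\usepackage{amsfonts,amssymb,enumerate}

\def\C{\mathbb{C}}\def\P{\mathbb{P}}
\def\cO{\mathcal{O}}\def\cA{\mathcal{A}}\def\cP{\mathcal{P}}
\def\cK{\mathcal{K}}\def\cN{\mathcal{N}}\def\cJ{\mathcal{J}}
\def\cm{\mathfrak{m}}\def\Si{\Sigma}\def\De{\Delta}\def\Om{\Omega}\def\la{\lambda}
\def\di{\partial}\def\smin{\setminus}
\DeclareMathOperator{\Der}{Der}\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\coker}{coker}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\codim}{codim}
\def\Acod{\cA_e\text{-}\codim}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Conjecture}[Lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Example}[Lemma]{Example}

\title[Mond's conjecture in corank two]{Mond's conjecture in corank two.\\ Logarithmic forms via Hilbert schemes of points}
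\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f:(\C^n,S)\to(\C^{n+1},0)$ be a finitely determined map germ. Mond conjectured that the $\cA_e$-codimension of $f$ is at most its image Milnor number, with equality when $f$ is weighted homogeneous.

We prove this, for every $n$, when each branch of $f$ has corank at most one or is of Boardman type $\Si^{2,0}$, the generic type in corank two. We then show that the conjecture is false in corank two: it fails for a weighted homogeneous germ $(\C^8,0)\to(\C^9,0)$ of multiplicity seven.

Both results come from a description of the logarithmic forms along the image of a stable map in terms of vector bundles on Hilbert schemes of points of the plane.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setup}
Let $f:(\C^n,S)\to(\C^{n+1},0)$ be a holomorphic map germ, where $S$ is a finite set. Its deformations, up to coordinate changes in the source and the target, are governed by the tangent module
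\[
T^1_f=\theta(f)/\big(tf(\theta_n)+\omega f(\theta_{n+1})\big),\qquad \Acod(f):=\dim_\C T^1_f.
\]
The germ is stable if $T^1_f=0$, and it is finitely determined iff $\Acod(f)<\infty$. In the latter case each branch of $f$ has a finite-dimensional local algebra $Q=\cO_{\C^n,s}/f^*\cm\cdot\cO_{\C^n,s}$. The embedding dimension of $Q$ is the \emph{corank} of the branch, and $\dim_\C Q$ is its \emph{multiplicity}. Our general reference is \cite{MNB}.

\subsection{The image Milnor number}
Suppose $f$ is finitely determined and can be perturbed to a stable map. This is always possible in Mather's nice dimensions, $n\le14$. The image of the perturbation is homotopy equivalent to a wedge of $n$-spheres. Their number $\mu_I(f)$ is the \emph{image Milnor number}.

\begin{Conjecture}[\cite{Mond91}]\label{Conj}
$\Acod(f)\le\mu_I(f)$, with equality if $f$ is weighted homogeneous.
\end{Conjecture}

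This is the analogue for maps of the inequality $\tau\le\mu$ for isolated hypersurface singularities. It is known for $n\le2$, and for monogerms of corank one when $n=3$; see \S\ref{Sec.Relation}.

\subsection{Nodal germs}
\begin{Definition}
A finite map germ is \emph{nodal} if the local algebra of each of its branches is a quotient of $\C\{x,y\}/(xy)$.
\end{Definition}

\begin{Example}\label{Ex.Nodal}
\begin{enumerate}[i.]
\item Every finite germ of corank at most one is nodal.
\item A branch of corank two has the form $(x,y,u)\mapsto(g_1,g_2,g_3,u)$, with $g_i(x,y,0)\in(x,y)^2$. It is nodal iff some linear combination of the $g_i(x,y,0)$ has non-degenerate quadratic part. This is the Boardman type $\Si^{2,0}$. The condition fails only if the three quadratic parts are multiples of the square of one linear form.
\item By \cite[Theorem 1]{Ran}, the nodal algebras are
\[
\C\{x\}/(x^i),\qquad \C\{x,y\}/(xy,x^i+y^j),\qquad \C\{x,y\}/(xy,x^i,y^j).
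\]
\end{enumerate}
\end{Example}

\subsection{Contents of the paper}
The results are stated in \S\ref{Sec.Results}. In \S\ref{Sec.Background} we recall the reduction of the conjecture to the freeness of a relative tangent module, and relate this module to logarithmic forms. We also set up the relative Hilbert schemes of a stable map of corank two.

The proofs are in \S\ref{Sec.Proofs}. We filter the logarithmic forms by iterated residues, which are sections of vector bundles on these Hilbert schemes. For nodal germs the bundles have no higher direct images, and the conjecture follows. For a germ built on three binary cubics, the Hilbert scheme of three points carries a class in $H^1$. This class forces the conjecture to fail.

\section{The main results}\label{Sec.Results}

\subsection{Notations and Conventions}\label{Sec.Notations}
Throughout, $F:X\to Y$ is a finite stable map of manifolds, with $\dim Y=N$ and $\dim X=N-1$. We do not distinguish a germ from a small representative. The image is $D\subset Y$, and $h$ is a reduced equation of $D$. The sheaves $\Der(-\log D)$ and $\Om^p(\log D)$ are those of \cite{Saito}; they are reflexive. The divisor $D$ is \emph{tame} if $\pd\Om^p(\log D)\le p$ for all $p$, where $\pd$ is the projective dimension over $\cO_Y$.

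Let $\pi:Z_k\to Y$ be the relative Hilbert scheme of subschemes of length $k$ in the fibres of $F$. Thus $Z_0=Y$ and $Z_1=X$. Let $B$ be the tautological bundle, with fibre $\cO_\xi$ at $\xi$, and let $\De\subset Z_k$ be the locus of non-reduced subschemes. If $F$ has corank at most two, then $Z_k$ is smooth and
\[
E^a_k:=\Om^a_{Z_k}(\log\De)\otimes\det B
\]
is a vector bundle (Lemma \ref{Lem.Hilb}). Off $\De$, its sections are the $a$-forms on the space of ordered $k$-tuples that alternate under permutations.

Let $Y^\circ\subset Y$ be the open set over which $F$ is an immersion. There $D$ has normal crossings. Define $W_k\Om^p\subseteq\Om^p(\log D)$ to consist of the forms whose restriction to $Y^\circ$ lies in the $k$-th step of the weight filtration, i.e.\ has at most $k$ factors $dz_i/z_i$ in each term. Thus $W_0\Om^p=\Om_Y^p$ and $W_p\Om^p=\Om^p(\log D)$. Over $Y^\circ$ the $k$-fold residue is a surjection $\Res_k:W_k\Om^p\to\pi_*E_k^{p-k}$ with kernel $W_{k-1}\Om^p$, \cite[\S3.1]{Deligne}.

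\subsection{The conjecture for nodal germs}

\begin{Theorem}\label{Thm.Nodal}
Let $f:(\C^n,S)\to(\C^{n+1},0)$ be finitely determined and nodal, with $n$ arbitrary. Then $f$ has a stable perturbation, and $\Acod(f)\le\mu_I(f)$. Equality holds if $f$ is weighted homogeneous.
\end{Theorem}

\begin{Corollary}\label{Cor}
Conjecture \ref{Conj} holds, in all dimensions, for the germs whose branches have multiplicity at most four.
\end{Corollary}

\subsection{The failure in corank two}
Let $\cP_d$ be the space of maps $\C^2\to\C^3$ whose components are forms of degree $d$ in $x,y$. Put
\[
g=(x^2y,\ xy^2,\ x^3-y^3)\in\cP_3.
\]

\begin{Theorem}\label{Thm.Counter}
Take general $a_1,\dots,a_4\in\cP_2$ and general $b_1,b_2,c_{ij}\in\cP_1$, $1\le i\le j\le4$. Define $f:(\C^8,0)\to(\C^9,0)$ by
\[
f(x,y,u_1,\dots,u_4,v_1,v_2)=\Big(g+\sum u_ia_i+\sum v_jb_j+\sum u_iu_jc_{ij},\ u,\ v\Big).
\]
Then $f$ is finitely determined and $\Acod(f)>\mu_I(f)$.
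\end{Theorem}

This germ has corank two and multiplicity seven, and lies in the nice dimensions. It is weighted homogeneous, with $x,y,u_i$ of weight $1$ and $v_j$ of weight $2$. So both parts of Conjecture \ref{Conj} fail for it.

\subsection{Logarithmic forms along a stable image}
Both theorems rest on the following statement.

\begin{Theorem}\label{Thm.Forms}
Let $F$ be stable and nodal.
\begin{enumerate}
\item $R^q\pi_*E_k^a=0$ for $q>0$, and $\pi_*E_k^a$ is either zero or Cohen--Macaulay of codimension $k$.
\item The residue extends to an isomorphism $W_k\Om^p/W_{k-1}\Om^p\cong\pi_*E_k^{p-k}$ on all of $Y$.
\item The divisor $D$ is tame.
\end{enumerate}
\end{Theorem}

\subsection{Remarks}
\subsubsection{}
There are three Boardman types in corank two. The conjecture holds for $\Si^{2,0}$ and fails for $\Si^{2,2}$. We do not decide the intermediate type $\Si^{2,1}$. Nor do we decide whether $n=8$ is the least dimension in which the conjecture fails in corank two.

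\subsubsection{}
The proof of Theorem \ref{Thm.Counter} uses no machine computation, and it does not find the two numbers. They are the number of generators and the rank of one module, and we show that this module is not free.

\subsection{Relation to the known results}\label{Sec.Relation}
\subsubsection{}
Conjecture \ref{Conj} was proved for $n=2$ in \cite{dJvS}, \cite{Mond91}, and for $n=1$ in \cite{Mond95}. Recently Rim\'anyi proved it for the germs $(\C^3,0)\to(\C^4,0)$ of corank one, \cite{Rimanyi}. Otherwise, for $n\ge3$ it was known in special classes, such as the germs of corank one and codimension one, \cite{CMW}, and augmentations. See \cite[\S1]{Rimanyi} for further references.

\subsubsection{}
The analogue for maps $\C^n\to\C^p$, $n\ge p$, is a theorem of Damon and Mond, \cite{DM}. They use the freeness of the discriminant and a determinantal depth argument. For images, the reduction to the Cohen--Macaulay property of a relative Jacobian module is due to Fern\'andez de Bobadilla, Nu\~no-Ballesteros and Pe\~nafort Sanchis, \cite{FNP}. Proposition \ref{Prop.Criterion} is a version of their criterion.

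\subsubsection{}
Tameness comes from the theory of arrangements. It replaces freeness in the proofs of Cohen--Macaulayness in \cite{CDFV} and \cite{Walther}, and Lemma \ref{Lem.BR} follows the same idea. Hilbert schemes were used as multiple point spaces in \cite{Kleiman}. Part 2 of Theorem \ref{Thm.Forms} is a coherent counterpart of the description of the cohomology of an image by alternating classes, \cite{GM}.

\section{Background and Preparations}\label{Sec.Background}

\subsection{Stable germs}\label{Sec.Stable}
The map $F$ is the normalization of $D$, so a vector field on $Y$ lifts to $X$ iff it is tangent to $D$. Stability therefore gives an exact sequence
\begin{equation}\label{Eq.Lift}
0\to\Der(-\log D)\to\theta_Y\to F_*\coker(dF)\to0.
\end{equation}
As $dF$ is injective, $\pd F_*\coker(dF)\le2$. Hence $\pd\Der(-\log D)\le1$.

We use two facts from Mather's theory, see \cite{MNB}.
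\begin{enumerate}[(S1)]
\item A stable germ is determined by $N$ and its local algebras. The points $z\in Y$ over which $F$ has a given type form a manifold, called a \emph{stratum}. Its tangent space at $z$ consists of the values at $z$ of the fields in $\Der(-\log D)$.
\item For a stable germ with $m$ branches one can write $Y=Y_1\times\dots\times Y_m$, so that the $i$-th branch is the product of a stable monogerm into $Y_i$ and the identity of the other factors.
\end{enumerate}

Suppose $F$ has corank at most two. Then $X$ embeds over $Y$ as
\[
X=\{G=0\}\subset P\times Y,\qquad G=(G_1,G_2,G_3),
\]
where $P$ is a disjoint union of open subsets of $\C^2$, with coordinates $x,y$. In these terms $\coker(dF)=\cO_X^3/(\di_xG,\di_yG)$. By \eqref{Eq.Lift}, for every subscheme $\xi\subseteq F^{-1}(z)$,
\begin{equation}\label{Eq.Stab}
dG:\ \cO_\xi\di_x\oplus\cO_\xi\di_y\oplus T_zY\to\cO_\xi^3\quad\text{is surjective.}
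\end{equation}
Conversely, this condition for $\xi=F^{-1}(z)$ is Mather's criterion for stability over $z$.

For a nodal branch of corank two, the Morse lemma with parameters allows us to take
\begin{equation}\label{Eq.Node}
G_1=xy-c,\qquad c\in\cO_Y.
\end{equation}
In particular, being nodal is an open condition.

\begin{Lemma}\label{Lem.Euler}
A stable nodal germ has finitely many strata. At each $z\in D$ there is a germ of a vector field $\chi_z$ with $\chi_z(z)=0$ and $\chi_zh=h$.
\end{Lemma}
\begin{proof}
There are finitely many nodal algebras of each length, by Example \ref{Ex.Nodal}. This gives the first claim.

Each of these algebras belongs to a finite weighted homogeneous germ $\C\to\C^2$ or $\C^2\to\C^3$. By (S1), the first monogerm in the decomposition (S2) at $z$ is then an immersion or a homogeneous unfolding of such a germ, up to a trivial factor. Its Euler field $\chi$ vanishes at $z$ and satisfies $\chi h=\la h$. Restricting the equation of this branch to zero parameter values shows that $\la(z)>0$. Put $\chi_z=\chi/\la$.
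\end{proof}

\subsection{The relative tangent module}\label{Sec.T}
Let $f$ be finitely determined, and let $F=(f_t,t)$ be a stable unfolding of $f$. Let $\rho=(t_1,\dots,t_r):Y\to\C^r$ be the projection to the parameters, and put $s=n+1=N-r$. We assume:
\begin{enumerate}[(A1)]
\item $\chi h=h$ for some vector field $\chi$ on $Y$;
\item $F$ is nodal outside a closed analytic set $\Si\subset Y$ with $\codim\Si>s$ and $\Si\cap\rho^{-1}(0)\subseteq\{0\}$.
\end{enumerate}
If $f$ is nodal, both hold with $\Si=\varnothing$, since $f$ and $F$ have the same local algebras.

Let $\Theta=\{\eta\in\theta_Y\mid \eta h=0\}$, so that $\Der(-\log D)=\Theta\oplus\cO_Y\chi$. Define
\[
T=\coker\big(d\rho:\Theta\to\cO_Y^r\big).
\]

\begin{Proposition}\label{Prop.Criterion}
The module $T$ is finite over $\C\{t\}$, of rank $\mu_I(f)$. Moreover $\Acod(f)\le\dim_\C T/(t)T$, with equality if $F$ is a homogeneous unfolding of a weighted homogeneous germ $f$.
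\end{Proposition}
\begin{proof}
Let $T'=T/\cO_Y\cdot d\rho(\chi)$, the cokernel of $d\rho$ on $\Der(-\log D)$. By \eqref{Eq.Lift}, the restriction of $T'$ to $\rho^{-1}(t)$ is the sheaf $T^1_{f_t}$. This gives the inequality. In the homogeneous case we can take for $\chi$ a multiple of the Euler field by a unit, as in Lemma \ref{Lem.Euler}. Then $d\rho(\chi)\in(t)\cO_Y^r$, and we get equality.

Let $z\in D\smin\Si$, and suppose $f_t$ is stable over $z$, where $t=\rho(z)$. Then $T'_z=0$. As $\Der(-\log D)_z$ is generated by $\Theta_z$ and $\chi_z$, and $\chi_z(z)=0$, Nakayama's lemma gives $T_z=0$.

Off $D$, the map $\eta\mapsto\eta h$ identifies $\theta_Y/\Theta$ with $\cO_Y$. So there the restriction of $T$ to $\rho^{-1}(t)$ is the Jacobian algebra of $h_t:=h|_{\rho^{-1}(t)}$.

It follows that $T/(t)T$ is supported at the origin, so $T$ is finite over $\C\{t\}$. A general fibre of $\rho$ misses $\Si$. By Sard's theorem it is transverse to the finitely many strata of $Y\smin\Si$, so $f_t$ is stable. The rank of $T$ is thus the sum of the Milnor numbers of $h_t$ at its critical points off $D$. By Siersma's theorem this sum is $\mu_I(f)$; see \cite{Siersma} and \cite[\S2]{FNP}.
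\end{proof}

\subsection{A complex of Buchsbaum--Rim type}\label{Sec.BR}
We keep the setting of \S\ref{Sec.T}. The sheaf $\Om^p(\log D)$ is the dual of $\bigwedge^p\Der(-\log D)$. So, with $\Om_0^p:=(\bigwedge^p\Theta)^\vee$,
\begin{equation}\label{Eq.Split}
\Om^p(\log D)=\Om_0^p\ \oplus\ \tfrac{dh}{h}\wedge\Om_0^{p-1}.
\end{equation}
The module $\Theta$ is reflexive of rank $N-1$, with trivial determinant. Hence $\Om_0^{N-2}\cong\Theta$.

Let $R$ be the vector space with basis $dt_1,\dots,dt_r$, and let $\tau_i\in\Om_0^1$ be the restriction of $dt_i$ to $\Theta$. Define a complex $0\to C_s\to\dots\to C_0$ by
\[
C_0=\cO_Y^r,\qquad C_1=\Theta,\qquad C_{j+2}=\Om_0^{s-2-j}\otimes\Sym^jR\quad(0\le j\le s-2).
\]
The map $C_1\to C_0$ is $d\rho$. The map $C_2\to C_1$ is the product with $\tau_1\wedge\dots\wedge\tau_r$. The other maps are $\sum_i(\tau_i\wedge)\otimes\di/\di(dt_i)$.

\begin{Lemma}\label{Lem.BR}
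On any open set where $D$ is tame, $C_\bullet$ is a resolution of $T$, and $\pd T\le s$.
\end{Lemma}
\begin{proof}
Off the support of $T$ we have locally $\Theta=\Theta'\oplus\cO_Y^r$, with $\Theta'=\ker d\rho$ reflexive of rank $s-1$. The part $C_{\ge2}$ is then the direct sum, over $e\ge0$, of the complexes
\[
\big(\textstyle\bigwedge^{s-2-e}\Theta'\big)^\vee\otimes\big[\Sym^eR\to\Sym^{e-1}R\otimes R\to\dots\to\bigwedge^eR\big].
\]
These are exact for $e>0$, while the summand $e=0$ maps isomorphically onto $\Theta'$. So the homology of $C_\bullet$ lives on the support of $T$, which has codimension at least $s$.

We have $\pd C_j\le s-j$ for all $j$. For $j\ge2$ this is tameness, and for $j=1$ it follows from \eqref{Eq.Lift}. Thus at any prime of height at least $s$ the depth of $C_j$ is at least $j$. If the higher homology were non-zero, localizing at a minimal prime of its support would contradict the acyclicity lemma, \cite[Lemma 20.11]{Eisenbud}. So $C_\bullet$ is a resolution, and the same bounds give $\pd T\le s$.
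\end{proof}

\subsection{The relative Hilbert schemes}\label{Sec.Hilb}
Let $P^{[k]}$ be the Hilbert scheme of $k$ points on a smooth surface $P$. It is smooth of dimension $2k$. The non-reduced subschemes form a divisor, whose ideal is isomorphic to $(\det B)^{2}$. We use three more facts.
\begin{enumerate}[(H1)]
\item The subschemes supported at no more than $k-\nu$ points form a set of codimension $\nu$, \cite{Briancon}.
\item The natural map $B\di_x\oplus B\di_y\to T_{P^{[k]}}$ is an isomorphism onto the sheaf of vector fields tangent to the divisor of non-reduced subschemes, \cite{Stapleton}.
\item For $P=\C^2$ the bundles $\bigwedge^iB^\vee\otimes\bigwedge^jB$ have no higher cohomology. This is a special case of \cite[Theorem 1.2]{Krug}, which rests on \cite{Haiman}.
\end{enumerate}

\begin{Lemma}\label{Lem.Hilb}
Let $F$ be stable of corank at most two.
\begin{enumerate}
\item $Z_k$ is empty or smooth of dimension $N-k$. The subschemes supported at no more than $k-\nu$ points form a subset of codimension at least $\nu$.
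\item There is an exact sequence of vector bundles on $Z_k$,
\[
0\to(B^\vee)^{\oplus3}\xrightarrow{\ dG^\vee\ }(B^\vee)^{\oplus2}\oplus\pi^*\Om_Y^1\to\Om^1_{Z_k}(\log\De)\to0.
\]
\item $(E_k^a)^\vee\otimes\omega_{Z_k}\cong E_k^{N-k-a}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
{\bf 1.} The scheme $Z_k\subset P^{[k]}\times Y$ is the zero scheme of the section $G$ of $B^{\oplus3}$. By \eqref{Eq.Stab} this section is transverse to zero.

Let $M\subset P^{[k]}$ be a closed analytic set preserved by the flows of vector fields on $P$. Its smooth part is tangent to the image of $B\di_x\oplus B\di_y$. So $G$ remains transverse to zero on $M_{\rm reg}\times Y$. The same applies to the successive singular loci of $M$. Hence $Z_k\cap(M\times Y)$ has codimension at least $\codim M$ in $Z_k$. Now use (H1).

{\bf 2.} By the previous paragraph, outside a subset of codimension two $Z_k$ meets the boundary divisor of $P^{[k]}\times Y$ only at its smooth points, and transversely. There, by (H2), the kernel of $dG:B^{\oplus2}\oplus\pi^*T_Y\to B^{\oplus3}$ is $\Der(-\log\De)$. Both sheaves are reflexive, so they agree everywhere. Dualize.

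{\bf 3.} This follows from $\det\Om^1_{Z_k}(\log\De)=\omega_{Z_k}(\De)$ and $\cO(-\De)\cong(\det B)^2$.
\end{proof}

\subsection{Weights in cohomology}
Let $Z$ be a smooth variety with a $\C^*$-action. Suppose it is equivariantly projective over an affine variety whose coordinate ring is generated in positive weights. Weights always refer to functions and sections. So if $x$ has weight $1$, then $dx$ has weight $1$ and $\di_x$ has weight $-1$. A subscript $e$ denotes the part of weight $e$.

For a component $M$ of the fixed locus, let $T^+$ and $\Om^+$ be the parts of positive weight in $T_Z|_M$ and $\Om^1_Z|_M$. Let $c$ be the rank of $T^+$. The next lemma is standard, compare \cite[\S2]{Teleman}.

\begin{Lemma}\label{Lem.BB}
Let $E$ be an equivariant vector bundle on $Z$. There is a spectral sequence converging to $H^q(Z,E)_e$, whose initial terms of total degree $q$ add up to
\[
\bigoplus_M H^{q-c}\Big(M,\big(E|_M\otimes\det T^+\otimes\Sym(T^+\oplus\Om^+)\big)_e\Big).
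\]
In particular, $M$ contributes nothing if all weights of $E|_M\otimes\det T^+$ exceed $e$.
\end{Lemma}
\begin{proof}
Filter $Z$ by the attracting sets of the components $M$, \cite{BB}. Each of these sets is smooth of codimension $c$ and affine over $M$, and its normal bundle restricts to $T^+$. Filter the local cohomology of $E$ along such a set by the order of the pole, and then by the powers of the ideal of $M$. Only finitely many steps occur in each weight.
\end{proof}

\section{Proofs, examples and corollaries}\label{Sec.Proofs}

\subsection{The higher direct images}
\emph{Proof of part 1 of Theorem \ref{Thm.Forms}.}
We first prove the vanishing. Under the decomposition (S2), $Z_k$ is a disjoint union of products of the relative Hilbert schemes of the factors, and $E_k^a$ is a sum of external products. By the K\"unneth formula we may assume that $F$ is a monogerm. If its corank is at most one, or if $k\le1$, then $\pi$ is finite. So we assume \eqref{Eq.Node} and $k\ge2$.

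By \cite[Theorem 1]{Ran}, the ideals of colength $k$ in $\C\{x,y\}/(xy)$ form a chain of projective lines $\Gamma=\Gamma_1\cup\dots\cup\Gamma_{k-1}$ with ordinary nodes. Here
\[
\Gamma_i=\big\{(\alpha x^i+\beta y^j,\ x^{i+1},\ y^{j+1})\ \big|\ [\alpha:\beta]\in\P^1\big\},\qquad j=k-i.
\]
The scheme-theoretic fibre $\Phi=\pi^{-1}(0)$ is supported in $\Gamma$, so $\dim\Phi\le1$. Hence $R^q\pi_*=0$ for $q\ge2$, and $R^1\pi_*$ is right exact. By Nakayama's lemma it suffices to prove $H^1(\Phi,E_k^a|_\Phi)=0$.

\smallskip
{\bf Step 1.} \emph{If $E$ is a vector bundle on $\Phi$ and $H^1(\Phi_{\rm red},E)=0$, then $H^1(\Phi,E)=0$.}

Consider the characteristic polynomials of $x$ and $y$ acting on $B$. Their non-leading coefficients are global functions on $\Phi$, and generate a nilpotent ideal $\cJ$. Let $\Phi_0=V(\cJ)$.

Near a point of $\Gamma_i$ with $\alpha\beta\ne0$, the universal ideal on the curve $xy=0$ is generated by one element,
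\[
\varphi=x^i+\sum_{0\le m<i}p_mx^m+\sum_{0<m<j}q_my^m+q_jy^j,\qquad q_j\text{ a unit}.
\]
The quotient $B/yB$ is defined by $\varphi(x,0)$ and is free of rank $i$, while $x$ kills $yB$. So the characteristic polynomial of $x$ is $x^j\varphi(x,0)$. Similarly, that of $y$ is $y^i\varphi(0,y)/q_j$. Thus all the $p_m$, and all the $q_m$ with $m<j$, vanish on $\Phi_0$. So near this point $\Phi_0$ is a subscheme of the line with coordinate $q_j$.

Therefore the nilradical of $\cO_{\Phi_0}$ has finite support, and $H^1(\Phi_0,E)=0$. Each $\cJ^m/\cJ^{m+1}$ is a quotient of a sum of copies of $\cO_{\Phi_0}$. As $H^1$ is right exact on $\Phi$, the claim follows.

\smallskip
{\bf Step 2.} On $\Gamma$ define the vector bundle
\[
\cN=\ker\big(B\di_x\oplus B\di_y\to B/\cO\cdot1\big),\qquad \eta\mapsto\eta(xy).
\]
The map is surjective, so $\cN$ has rank $k+1$. By \eqref{Eq.Node}, on $\Phi_{\rm red}$ the kernel of $dG$ is a subbundle of $\cN\oplus\cO^N$. By Lemma \ref{Lem.Hilb}, $E_k^a|_{\Phi_{\rm red}}$ is then a quotient of a sum of bundles $\bigwedge^b\cN^\vee\otimes\det B$. So it remains to prove
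\begin{equation}\label{Eq.Chain}
H^1\big(\Gamma,\textstyle\bigwedge^b\cN^\vee\otimes\det B\big)=0\quad\text{for all }b.
\end{equation}

\smallskip
{\bf Step 3.} On $\Gamma_i$ the bundle $B$ is the sum of the trivial bundle with basis $1,x,\dots,x^{i-1},y,\dots,y^{j-1}$ and of $L=\langle x^i,y^j\rangle/(\alpha x^i+\beta y^j)\cong\cO(1)$. Hence $\det B$ has degree $1$, and $\cN|_{\Gamma_i}$ is the sum of the following line bundles:
\begin{itemize}
\item $L\di_x$ and $L\di_y$, of degree $1$;
\item those spanned by $x^m\di_x$, $0<m<i$, and by $y^m\di_y$, $0<m<j$, of degree $0$;
\item the one spanned by $\beta y^{j-1}\di_x+\alpha x^{i-1}\di_y$, of degree $-1$.
\end{itemize}
The node $\Gamma_i\cap\Gamma_{i+1}$ is the ideal $(x^{i+1},y^j)$. There the two decompositions give the same lines, spanned by monomial vector fields. So $\cN$ is a sum of line bundles on $\Gamma$. The degrees of the summands on $(\Gamma_i,\Gamma_{i+1})$ are $(0,0)$, except for the four whose fibres at the node are
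\[
x^i\di_x:(1,0),\qquad y^{j-1}\di_y:(0,1),\qquad x^i\di_y:(1,-1),\qquad y^{j-1}\di_x:(-1,1).
\]
Thus $\bigwedge^b\cN^\vee\otimes\det B$ is a sum of line bundles $\mathcal L$ whose degrees $d_i=\deg\mathcal L|_{\Gamma_i}$ satisfy $d_i\ge-1$ and $d_i+d_{i+1}\ge0$. Such an $\mathcal L$ has degree at least $-1$ on every connected subchain.

Suppose $H^1(\Gamma,\mathcal L)\ne0$. Take a non-zero section of $\omega_\Gamma\otimes\mathcal L^{-1}$, and a connected component $\Gamma'$ of its support. We get a section of $\omega_{\Gamma'}\otimes\mathcal L^{-1}$ that is non-zero on each component of $\Gamma'$. Then $\deg\mathcal L|_{\Gamma'}\le-2$, a contradiction. This proves \eqref{Eq.Chain}, and so the vanishing.

\smallskip
Finally, duality for $\pi$ and part 3 of Lemma \ref{Lem.Hilb} give
\[
\mathcal{E}xt^{k+q}_{\cO_Y}(\pi_*E_k^a,\omega_Y)\cong R^q\pi_*E_k^{N-k-a}.
\]
This vanishes for $q\neq0$. So $\pi_*E_k^a$ is zero or Cohen--Macaulay of codimension $k$. \qed

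\subsection{The weight filtration}
\emph{Proof of parts 2 and 3 of Theorem \ref{Thm.Forms}.}
For $z\in Y$ let $l(z)$ be the length of $F^{-1}(z)$, and let $\nu(z)=l(z)-\#F^{-1}(z)$. Over $Y^\circ=\{\nu=0\}$ there is nothing to prove.

\smallskip
{\bf Step 1. The cross-cap.} Let $F(u,x)=(u,x^2,ux)=(u,v,w)$. Then $h=h_+h_-$, with $h_\pm=w\pm ux$. We have $E_1^a=\Om_X^a$. The space $Z_2$ is the $v$-axis, and $E_2^0$, $E_2^1$ are generated by $x$, $dx$ respectively.

The residue $\Res_1$ of a form in $W_1$ is holomorphic on $X\smin\{0\}$, hence on $X$. The sheaf $\Om^3(\log D)$ is generated by
\[
\frac{du\wedge dv\wedge dw}{h}=\pm\frac{dh_+}{h_+}\wedge\frac{dh_-}{h_-}\wedge dx,
\]
whose double residue is $\pm dx$. The logarithmic $2$-forms are the contractions of this form with logarithmic vector fields. These fields are tangent to the $v$-axis and vanish at the origin. So the double residues of $2$-forms are multiples of $x$. Thus all the residues are regular.

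For surjectivity take the logarithmic forms
\[
\eta_0=\frac{dh}{h},\qquad \eta_1=x\cdot d\log\frac{h_-}{h_+}=\frac{2uv\,dw-2vw\,du-uw\,dv}{h}.
\]
The forms $\eta_0,\eta_1,d\eta_1$ lie in $W_1$. Their residues $1,x,\pm dx$ generate $F_*\Om_X^\bullet$ over $\Om_Y^\bullet$. The double residue of $\eta_0\wedge\eta_1$ is $\pm2x$. So part 2 holds for the cross-cap.

\smallskip
{\bf Step 2. The points with $\nu=1$.} By (S2), near such a point $(Y,D)$ is the product of a cross-cap and a normal crossing pair. The sheaf $\Om^\bullet(\log D)$ is the external product of those of the factors, since both sheaves are reflexive and they agree in codimension one. By Step 1, the product of the two weight filtrations has the quotients $\pi_*E_k^{p-k}$. It agrees with $W$ over $Y^\circ$, and its quotients have no sections supported off $Y^\circ$. So it equals $W$.

\smallskip
{\bf Step 3. The remaining points.} Consider the closed analytic set $\Xi_k=\pi(Z_k)\cap\{\nu\ge2\}$. By Lemma \ref{Lem.Hilb}, applied to $Z_l$, the points with given values $l,\nu$ form a set of dimension at most $N-l-\nu$. Over such a point the fibre of $Z_k$ is a union of products of Hilbert schemes of the local algebras. Each factor has dimension at most one, and it is a point if it parametrizes subschemes of full length. So the fibre has dimension at most $l-k$. Therefore
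\[
\codim_Y\Xi_k\ge k+2,\qquad \codim_{Z_k}\pi^{-1}(\Xi_k)\ge2.
\]

By the second inequality and Hartogs' theorem on $Z_k$, the residue extends to a map $W_k\Om^p\to\pi_*E_k^{p-k}$ on $Y$. Its kernel is $W_{k-1}\Om^p$. By descending induction on $k$, all these sheaves are coherent.

We prove surjectivity by ascending induction on $k$. By the inductive hypothesis and part 1, $\pd W_{k-1}\Om^p\le k-1$. So this sheaf has depth at least $3$ along $\Xi_k$, and $\mathcal H^2_{\Xi_k}(W_{k-1}\Om^p)=0$. The residue is surjective off $\Xi_k$. Hence any germ of a section of $\pi_*E_k^{p-k}$ lifts to a section of $W_k\Om^p$ on the complement of $\Xi_k$. The lift extends across $\Xi_k$, because $\Om^p(\log D)$ is reflexive. This proves part 2.

Now $\Om^p(\log D)$ is filtered by the modules $\pi_*E_k^{p-k}$, $0\le k\le p$, each of projective dimension at most $k$. This gives part 3. \qed

\subsection{The case of nodal germs}
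\emph{Proof of Theorem \ref{Thm.Nodal}.}
Take a stable unfolding $F$ of $f$. If $f$ is weighted homogeneous, choose $F$ homogeneous; the weights of the parameters need not be positive. A stable perturbation was found in the proof of Proposition \ref{Prop.Criterion}.

By Theorem \ref{Thm.Forms} and Lemma \ref{Lem.BR}, $\pd T\le s$. So $T$ has depth at least $N-s=r$. Being finite over $\C\{t\}$, it is free. Thus $\dim_\C T/(t)T=\mu_I(f)$, and Proposition \ref{Prop.Criterion} gives both claims. \qed

\smallskip
\emph{Proof of Corollary \ref{Cor}.}
The algebra of a branch of corank $c$ is defined by $c+1$ equations in $c$ variables. If $c\ge3$, its length is at least $\binom{c+1}{2}\ge6$. If $c=2$ and the length is at most four, the quadratic parts of the equations span at least a pencil. Any pencil of binary quadratic forms contains a non-degenerate one. So the germ is nodal. \qed

\subsection{The counterexample}
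We prove Theorem \ref{Thm.Counter}. In this subsection varieties, sheaves and cohomology are algebraic. The earlier statements apply, since they can be checked on analytic stalks.

\subsubsection{The stable unfolding}
Let $Y=\cP_2\oplus\cP_1\oplus\cP_0$, with points $z=(a,b,w)$. Thus $N=18$. Put
\[
G=g+a+b-w,\qquad X=\{G=0\}\subset\C^2\times Y.
\]
Give $x,y,a$ the weight $1$, $b$ the weight $2$, and $w$ the weight $3$. The map $g$ vanishes only at the origin, so the projection $F:X\to Y$ is finite. Its local algebra $Q=\C[x,y]/(g)$ has the basis $1,x,y,x^2,xy,y^2,x^3$, with $y^3=x^3$.

In $Q^3$ we have $x\di_yg=(x^3,0,0)$, $y\di_xg=(0,x^3,0)$ and $x\di_xg=(0,0,3x^3)$. Hence
\begin{equation}\label{Eq.Cubics}
\cP_3=\mathfrak{gl}_2\cdot g+\mathfrak{gl}_3\cdot g,
\end{equation}
and \eqref{Eq.Stab} holds at the origin. By homogeneity $F$ is stable everywhere. We take $h$ homogeneous, so (A1) holds with a constant multiple of the Euler field.

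Let $\Si\subset Y$ be the set over which $F$ is not nodal. At a given point of $\C^2$, the linear and quadratic Taylor terms of $G$ serve as coordinates on $\cP_2\oplus\cP_1$. At a non-nodal point the linear term vanishes, which is $6$ conditions. The quadratic term is a vector times the square of a linear form, which is $5$ more. So these points have codimension $11$ in $X$, and
\begin{equation}\label{Eq.Codim}
\codim_Y\Si=12.
\end{equation}

The germ $f$ is the pullback of $F$ by the embedding
\[
\iota:\C^9\to Y,\qquad \iota(u,v,w)=\Big(\sum u_ia_i,\ \sum v_jb_j+\sum u_iu_jc_{ij},\ w\Big).
\]
Complete the $a_i$ to a basis of $\cP_2$, and the $b_j$ to a basis of $\cP_1$. This presents $F$ as a homogeneous unfolding of $f$, with parameters $t_1,\dots,t_9$ of weights $1$ and $2$. Here $r=s=9$.

\subsubsection{Finite determinacy}

\begin{Lemma}\label{Lem.Finite}
For general $a_i,b_j,c_{ij}$ the germ $f$ is finitely determined, and $\iota^{-1}(\Si)=\{0\}$.
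\end{Lemma}
\begin{proof}
It suffices to show that every point $z=\iota(u,v,w)\ne0$ lies off $\Si$, and that $f$ is stable over it. Put $\xi=F^{-1}(z)$. By \eqref{Eq.Lift}, a covector at $z$ that kills the values of $\Der(-\log D)$ is the same as a linear form
\[
\la:\cO_\xi^3\to\C,\qquad \la\big(\cO_\xi\di_xG+\cO_\xi\di_yG\big)=0.
\]
We must show that $\la=0$ if this covector also kills the image of $d\iota$. Let $\la_d$ be the restriction of $\la$ to $\cP_d$. Then $\la_0=0$, and $\la$ is determined by $\la_1,\la_2$.

\smallskip
{\bf Step 1.} On the set $u\ne0$, the point $\iota(u,v,w)$ depends submersively on $(a_i,c_{ij},w)$. By Sard's theorem and \eqref{Eq.Codim}, a general $\iota$ misses $\Si$ on this set and is transverse to the finitely many strata of $Y\smin\Si$. So $\la=0$. From now on $u=0$.

\smallskip
{\bf Step 2.} \emph{For general $b_1,b_2$ we have $z\notin\Si$ and $\la_1=0$.}

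Suppose $v\ne0$, and let $Y'=\{a=0\}\cong\C^9$. A point $p\in\C^2$ of corank two determines $b=-dg_p$ and $w$. So $\dim(Y'\cap\Si)\le2$. Partition the intersections of $Y'$ with the strata of $Y\smin\Si$ into finitely many manifolds. By Sard's theorem, on $v\ne0$ the map $(v,w)\mapsto(\sum v_jb_j,w)\in Y'$ misses $\Si$ and is transverse to these manifolds. So $\la$ kills $T_zY'$, that is, $\la_1=0$.

Suppose $v=0$, so that $w\ne0$. The map $g$ is an immersion off the origin, and parametrizes the cone over a nodal cubic. So $\xi$ is reduced. It is one orbit of the cube roots of unity, or two such orbits if $w_1=w_2=0$. The form $\la$ is a combination of the forms $\psi\mapsto n_p(\psi(p))$, $p\in\xi$. Here $n_p$ is the conormal vector of $g$ at $p$, which up to a scalar depends only on $[p]\in\P^1$. Thus a non-zero $\la_1$ lies in a fixed subset of $\P(\cP_1^\vee)$ of dimension at most one. No point of this subset kills two general vectors $b_1,b_2$. So $\la_1=0$.

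\smallskip
{\bf Step 3.} For a linear vector field $\delta$, the element $\delta g$ differs from $\delta G$ by an element of $\cP_1$. For a constant matrix $M$, the element $Mg$ equals $M(w-b)$ in $\cO_\xi^3$. So \eqref{Eq.Cubics} gives $\la_3=0$. Thus each of the three components of $\la$ kills all forms of degrees $0$, $1$ and $3$.

Write $b=(b^1,b^2,b^3)$. The following elements vanish in $\cO_\xi$:
\begin{align*}
yG_1-xG_2&=(yb^1-xb^2)-(w_1y-w_2x),\\
x^2G_1-y^2G_2-xyG_3&=(\text{a cubic form})-(w_1x^2-w_2y^2-w_3xy).
\end{align*}
We also multiply the first one by $x$ and by $y$. It follows that each component of $\la$ kills the quadrics
\[
yb^1-xb^2,\qquad x(w_1y-w_2x),\qquad y(w_1y-w_2x),\qquad w_1x^2-w_2y^2-w_3xy.
\]
Moreover $\la_2$ kills $\di_xg$ and $\di_yg$. No non-zero combination of these two has all its components proportional to one quadric. So, for a given quadric $q\ne0$, the forms on $\cP_2$ that kill $\di_xg$, $\di_yg$ and $q\cdot\C^3$ make up a $\P^3$ in $\P(\cP_2^\vee)=\P^8$.

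Suppose $\la_2\ne0$. There are three cases.
\begin{enumerate}[i.]
\item If $(w_1,w_2)\ne0$, each component of $\la_2$ is a multiple of the evaluation at $(w_1,w_2)$. So $[\la_2]$ lies in a fixed $\P^1\times\P^2$.
\item If $w_1=w_2=0$ and $w_3\neq0$, then $[\la_2]$ lies in the $\P^3$ attached to $q=xy$.
\item Let $w=0$. Since $\la\ne0$ kills constants, $\xi$ is not a single reduced point. So either $b$ is not injective, or $g(p)+b(p)=0$ for some $p\ne0$. Such $b$ form a cone of dimension at most $5$ in $\cP_1$. It meets the general plane $\langle b_1,b_2\rangle$ in finitely many lines. The quadric $q=yb^1-xb^2$ is non-zero for every $b\ne0$ in this plane. So $[\la_2]$ lies in one of finitely many copies of $\P^3$.
\end{enumerate}
Thus $[\la_2]$ lies in a set of dimension $3$ that depends only on $b_1,b_2$. No point of this set kills four general vectors $a_1,\dots,a_4$. Hence $\la=0$.
\end{proof}

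By \eqref{Eq.Codim} and Lemma \ref{Lem.Finite}, the assumption (A2) holds.

\subsubsection{Cohomology in low weights}
We first describe the fibres of $\pi$ over the origin. For $k\le3$ they have dimension at most two, by (H1). The algebra $Q$ has no quotient $\C[\epsilon]/(\epsilon^4)$, since $g$ has no non-trivial zero. So for $k\ge4$ an ideal of colength $k$ in $Q$ lies in $\langle x^2,xy,y^2,x^3\rangle$. It either contains $x^3$ or lies in the socle $\langle xy,x^3\rangle$. Thus the reduced fibre is $\P^2$ for $k=4,5$, is $\P^1$ for $k=6$, and is a point for $k=7$. By semicontinuity and homogeneity,
\begin{equation}\label{Eq.Fibres}
\text{all fibres of }\pi:Z_k\to Y\text{ have dimension at most two.}
\end{equation}

\begin{Lemma}\label{Lem.Low}
Let $k+a\le7$ and $e\le3$.
\begin{enumerate}
\item $H^q(Z_k,E_k^a)_e=0$ for $q\ge1$, with the single exception $H^1(Z_3,E_3^4)_3\cong\C^3$.
\item $H^0(Z_k,E_k^a)_e=0$ for $k\ge5$.
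\item Every element of $H^0(Z_4,E_4^3)_3$ is the restriction of an alternating polynomial $3$-form on $(\C^2)^4\times Y$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $U_1=\langle dx,dy\rangle$, of weight $1$, and $U_3=\C^3$, of weight $3$. Put
\[
A=B^\vee\otimes U_3,\qquad A'=(B^\vee\otimes U_1)\oplus\Om_Y^1.
\]
By Lemma \ref{Lem.Hilb}, $\Om^1_{Z_k}(\log\De)=A'/A$ as an equivariant bundle on $Z_k$.

\smallskip
{\bf The case $k\ge5$.} The fixed points of $Z_k$ are the graded quotients of $Q$. For $k=5$ the Hilbert function is $(1,2,2)$. So $\det B$ has weight $6$, and the weights of $A'$ are at least $-1$. For $k=6,7$ the weight of $\det B$ is at least $8$, and the weights of $A'$ are at least $-2$. As $a\le7-k$, all weights of $E_k^a$ at the fixed points are at least $4$. By Lemma \ref{Lem.BB} there is no cohomology in weights $e\le3$.

\smallskip
For $k\le4$ we work on $(\C^2)^{[k]}\times Y$. Tensor the Koszul complex of $G$ with the complex $\Sym^jA\otimes\bigwedge^{a-j}A'$ of the map $A\to A'$. We get an equivariant resolution $\cK_\bullet$ of $E_k^a$, with
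\[
\cK_m=\bigoplus_{i+j=m}\textstyle\bigwedge^iA\otimes\Sym^jA\otimes\bigwedge^{a-j}A'\otimes\det B.
\]
The group $H^q(Z_k,E_k^a)$ is filtered by subquotients of the groups $H^{q+m}(\cK_m)$. Since $\bigwedge^jB^\vee\otimes\det B=\bigwedge^{k-j}B$, the bundle $\cK_0$ has no higher cohomology, by (H3).

\smallskip
{\bf The case $k\le2$.} The Hilbert--Chow map has fibres of dimension at most one. So $H^{q+m}(\cK_m)=0$ whenever $q,m\ge1$.

\smallskip
{\bf The case $k=3$.} There are two fixed components. We apply Lemma \ref{Lem.BB} to $\cK_m$, $m\ge1$.

The first component is the ideal $(x,y)^2$. Here $\det B$ has weight $2$, the weights of $A'$ are non-negative, and those of $A$ are at least $2$. So it contributes only in weights $\ge4$.

The second is the line of ideals $(\ell)+(x,y)^3$, with $\ell$ a linear form. Here $B=\cO\oplus L\oplus L^2$, with $L=\cO(1)$ of weight $1$. The bundle $T^+=\mathrm{Hom}(\langle\ell\rangle,L^2)\cong\cO(3)$ has weight $1$. The parts of lowest weight are as follows.
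\[
\begin{array}{l|c|l}
\text{bundle}&\text{weight}&\text{part of this weight}\\\hline
\det B&3&\cO(3)\\
\det T^+&1&\cO(3)\\
A&1&\cO(-2)^{\oplus3}\\
A'&-1&\cO(-2)^{\oplus2}\\
A'&0&\cO(-1)^{\oplus2}
\end{array}
\]
So the weights of $\cK_m\otimes\det T^+$ are at least $2+m$, and only $m=1$, $e=3$ remains. The bundle $\cK_1$ is the sum of the bundles $A\otimes\bigwedge^bA'\otimes\det B$ for $b=a$ and $b=a-1$. After tensoring with $\det T^+$, the part of weight $3$ of such a summand is
\[
\cO(3+3-4)\otimes\cO(-2)^{\oplus3}\otimes\textstyle\bigwedge^{b-2}\big(\cO(-1)^{\oplus2}\big)
=\Big(\bigwedge^{b-2}\big(\cO(-1)^{\oplus2}\big)\Big)^{\oplus3}.
\]
It has non-zero $H^1$ only for $b=4$, when it is $\cO(-2)^{\oplus3}$. As $T^+$ has rank one, we get $H^2(\cK_1)_3\cong\C^3$ for $a=4$. In all other cases $H^q(\cK_1)_e=0$ for $q\ge2$. Since $H^q(Z_3,E_3^a)_e\cong H^{q+1}(\cK_1)_e$ for $q\ge1$, part 1 follows for $k=3$.

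\smallskip
{\bf The case $k=4$.} Now $a\le3$. There are again two fixed components.

The first is the line of ideals $(\ell)+(x,y)^4$. Here $\det B$ has weight $6$, and $T^+$ has weights $1,2$. The weights of $A$ are non-negative, and the three lowest weights of $A'$ are $-2,-2,-1$. So this component contributes only in weights $\ge6+3-5=4$.

The second is the plane of graded quotients with Hilbert function $(1,2,1)$. Here $T^+=0$. The bundle $B$ is trivial in weights $0,1$, and is $\cO(1)$ in weight $2$. So $\det B=\cO(1)$ has weight $4$. The lowest part of $A$ is $\cO(-1)^{\oplus3}$, of weight $1$. The lowest part of $A'$ is $\cO(-1)^{\oplus2}$, of weight $-1$, and its part of weight $0$ is trivial. Thus the weights of $\cK_m$ are at least $2+m$. The part of weight $3$ in $\cK_1$ is a sum of copies of $\cO(1-1-2)=\cO(-2)$, which has no cohomology on $\P^2$.

So for $m\ge1$ the bundle $\cK_m$ has no cohomology in weights $e\le3$. Hence $H^q(Z_4,E_4^a)_e\cong H^q(\cK_0)_e$, which gives part 1. A section of $\cK_0$ defines an alternating form on the complement of the diagonals in $(\C^2)^4\times Y$. The diagonals have codimension two, so this form is polynomial. This gives part 3.
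\end{proof}

\subsubsection{End of the proof}
By Proposition \ref{Prop.Criterion}, $\Acod(f)$ is the minimal number of generators of $T$ over $\C\{t\}$, and $\mu_I(f)$ is its rank. So we must show that $T$ is not free.

Put $V=Y\smin\Si$. Theorem \ref{Thm.Forms} holds over $V$. By \eqref{Eq.Codim} and \eqref{Eq.Fibres}, $\pi^{-1}(\Si)$ has codimension at least $10-k$ in the manifold $Z_k$. Hence
\begin{equation}\label{Eq.Gr}
H^q\big(V,W_k\Om^p/W_{k-1}\Om^p\big)=H^q\big(\pi^{-1}V,E_k^{p-k}\big)=H^q\big(Z_k,E_k^{p-k}\big)\quad\text{for }q\le8-k.
\end{equation}

\smallskip
{\bf Step 1.} By \eqref{Eq.Gr}, Lemma \ref{Lem.Low} and \eqref{Eq.Split},
\begin{equation}\label{Eq.Vanish}
H^q(V,\Om_0^p)_e=0\qquad\text{for }q\ge1,\quad p+q\le7,\quad e\le3.
\end{equation}

\smallskip
{\bf Step 2.} \emph{We claim that $H^1(V,\Om_0^7)_3\ne0$.}

Write $W_k$ for $W_k\Om^7$. By \eqref{Eq.Gr} and Lemma \ref{Lem.Low}, $H^1(V,W_3/W_2)_3\cong\C^3$ and $H^2(V,W_2)_3=0$. So $H^1(V,W_3)_3\ne0$. This group injects into $H^1(V,W_7)_3$, provided every section of $W_7/W_3$ of weight $3$ lifts to $W_7$.

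By part 2 of the lemma, such a section lies in $W_4/W_3$. By part 3, its residue is a sum of terms
\[
\beta\wedge\sum_{\sigma\in\mathfrak S_4}\operatorname{sgn}(\sigma)\,\alpha_1(p_{\sigma(1)})\wedge\dots\wedge\alpha_4(p_{\sigma(4)}).
\]
Here $\beta$ is a polynomial form on $Y$, the $\alpha_i$ are polynomial forms on $\C^2$, and $(p_1,\dots,p_4)\in(\C^2)^4$.

We have $H^1(V,\Om_Y^\bullet)=0$ by \eqref{Eq.Codim}. So each $\alpha_i|_X$ is the residue of a form $\eta_i\in H^0(V,W_1\Om^\bullet)$. At a point of $Y^\circ$ where $D$ has the branches $z_j=0$, the form $\eta_i$ is $\sum_j\frac{dz_j}{z_j}\wedge\alpha_i(p_j)$ modulo holomorphic forms. Hence $\beta\wedge\eta_1\wedge\dots\wedge\eta_4$ is a section of $W_4$, and its fourfold residue is the displayed term, up to sign. This is the required lift.

Thus $H^1(V,\Om^7(\log D))_3\ne0$. The form $dh/h$ has weight $0$, and $H^1(V,\Om_0^6)_3=0$ by \eqref{Eq.Vanish}. So the claim follows from \eqref{Eq.Split}.

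\smallskip
{\bf Step 3.} Let $K=\ker(d\rho:\Theta\to\cO_Y^9)$. By Lemma \ref{Lem.BR}, over $V$ we have an exact sequence
\[
0\to\Om_0^0\otimes\Sym^7R\to\dots\to\Om_0^6\otimes R\to\Om_0^7\to K\to0.
\]
The weights of $R$ are positive. So \eqref{Eq.Vanish} gives $H^j(V,\Om_0^{7-j}\otimes\Sym^jR)_3=0$ for all $j\ge1$. Therefore $H^1(V,\Om_0^7)_3$ injects into $H^1(V,K)$. By Step 2,
\[
H^1(V,K)\ne0.
\]

Suppose $T$ is free over $\C\{t\}$. Then $\pd T\le9$, at the origin and hence, by homogeneity, everywhere. The exact sequence $0\to K\to\Theta\to\cO_Y^9\to T\to0$ and the bound $\pd\Theta\le1$ give $\pd K\le7$. By \eqref{Eq.Codim}, $K$ has depth at least $5$ along $\Si$. As $Y$ is affine, $H^1(V,K)=H^2_\Si(Y,K)=0$. This is a contradiction.

So $T$ is not free, and $\Acod(f)>\mu_I(f)$. \qed

\begin{thebibliography}{99}

\bibitem[Bia{\l}ynicki-Birula]{BB} A. Bia{\l}ynicki-Birula, \emph{Some theorems on actions of algebraic groups.} Ann. of Math. (2) 98 (1973), 480--497.

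\bibitem[Brian\c{c}on]{Briancon} J. Brian\c{c}on, \emph{Description de $\mathrm{Hilb}^n\C\{x,y\}$.} Invent. Math. 41 (1977), 45--89.

\bibitem[C.D.F.V.]{CDFV} D. Cohen, G. Denham, M. Falk, A. Varchenko, \emph{Critical points and resonance of hyperplane arrangements.} Canad. J. Math. 63 (2011), 1038--1057.

\bibitem[Cooper-Mond-Wik Atique]{CMW} T. Cooper, D. Mond, R. Wik Atique, \emph{Vanishing topology of codimension 1 multi-germs over $\mathbb R$ and $\C$.} Compositio Math. 131 (2002), 121--160.

\bibitem[Damon-Mond]{DM} J. Damon, D. Mond, \emph{$\cA$-codimension and the vanishing topology of discriminants.} Invent. Math. 106 (1991), 217--242.

\bibitem[de Jong-van Straten]{dJvS} T. de Jong, D. van Straten, \emph{Disentanglements.} Lecture Notes in Math. 1462, Springer, 1991, 199--211.

\bibitem[Deligne]{Deligne} P. Deligne, \emph{Th\'eorie de Hodge II.} Publ. Math. IH\'ES 40 (1971), 5--57.

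\bibitem[Eisenbud]{Eisenbud} D. Eisenbud, \emph{Commutative algebra with a view toward algebraic geometry.} Graduate Texts in Math. 150, Springer, 1995.

\bibitem[F.N.P.]{FNP} J. Fern\'andez de Bobadilla, J.J. Nu\~no-Ballesteros, G. Pe\~nafort Sanchis, \emph{A Jacobian module for disentanglements and applications to Mond's conjecture.} Rev. Mat. Complut. 32 (2019), 395--418.

\bibitem[Goryunov-Mond]{GM} V. Goryunov, D. Mond, \emph{Vanishing cohomology of singularities of mappings.} Compositio Math. 89 (1993), 45--80.

\bibitem[Haiman]{Haiman} M. Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture.} J. Amer. Math. Soc. 14 (2001), 941--1006.

\bibitem[Kleiman]{Kleiman} S.L. Kleiman, \emph{Multiple-point formulas II: the Hilbert scheme.} Lecture Notes in Math. 1436, Springer, 1990, 101--138.

\bibitem[Krug]{Krug} A. Krug, \emph{Remarks on the derived McKay correspondence for Hilbert schemes of points and tautological bundles.} Math. Ann. 371 (2018), 461--486.

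\bibitem[Mond91]{Mond91} D. Mond, \emph{Vanishing cycles for analytic maps.} Lecture Notes in Math. 1462, Springer, 1991, 221--234.

\bibitem[Mond95]{Mond95} D. Mond, \emph{Looking at bent wires: $\cA_e$-codimension and the vanishing topology of parametrized curve singularities.} Math. Proc. Cambridge Philos. Soc. 117 (1995), 213--222.

\bibitem[Mond-Nu\~no-Ballesteros]{MNB} D. Mond, J.J. Nu\~no-Ballesteros, \emph{Singularities of mappings.} Grundlehren Math. Wiss. 357, Springer, 2020.

\bibitem[Ran]{Ran} Z. Ran, \emph{A note on Hilbert schemes of nodal curves.} J. Algebra 292 (2005), 429--446.

\bibitem[Rim\'anyi]{Rimanyi} R. Rim\'anyi, \emph{Mond's conjecture for corank-one maps from $\C^3$ to $\C^4$.} arXiv:2610.03331.

\bibitem[Saito]{Saito} K. Saito, \emph{Theory of logarithmic differential forms and logarithmic vector fields.} J. Fac. Sci. Univ. Tokyo Sect. IA Math. 27 (1980), 265--291.

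\bibitem[Siersma]{Siersma} D. Siersma, \emph{Vanishing cycles and special fibres.} Lecture Notes in Math. 1462, Springer, 1991, 292--301.

\bibitem[Stapleton]{Stapleton} D. Stapleton, \emph{Geometry and stability of tautological bundles on Hilbert schemes of points.} Algebra Number Theory 10 (2016), 1173--1190.

\bibitem[Teleman]{Teleman} C. Teleman, \emph{The quantization conjecture revisited.} Ann. of Math. (2) 152 (2000), 1--43.

\bibitem[Walther]{Walther} U. Walther, \emph{The Jacobian module, the Milnor fiber, and the $D$-module generated by $f^s$.} Invent. Math. 207 (2017), 1239--1287.

\end{thebibliography}
\end{document}
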